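\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\def\sB{\mathcal B}
\def\sM{\mathcal M}
\def\dist{\mathrm{dist}}

\title{The least dilatation of pseudo-Anosov braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the least dilatation of a pseudo-Anosov braid on $n$ strands for every $n$. It is the least number that occurs as the largest root of $t^{a+b}-2t^a-2t^b+1$ with $a,b$ coprime and $a+b\le n$. This settles the six values of $n$ left open by Tsang and Zeng, and completes the list of least dilatations for marked spheres and for hyperelliptic mapping classes. For $n\ge7$ we also find all minimizing braids: modulo the center they form four conjugacy classes. The proof uses no computer search.
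\end{abstract}

\section{Introduction}

An element of the braid group $\sB(D,n)$ of the disk acts on the sphere, permuting $n$ marked points and fixing a further point $p_\infty$. If this mapping class is pseudo-Anosov, the braid is called {\it pseudo-Anosov} and has a dilatation greater than one. We write $\lambda(\sB(D,n))$ for the least such dilatation, and use the same notation for other sets of mapping classes. The case $n=3$ is classical. The minimum was found by Ko, Los and Song \cite{KLS} for $n=4$, by Ham and Song \cite{HS} for $n=5$, and by Lanneau and Thiffeault \cite{LT} for $n\le8$.

Hironaka and Kin \cite{HK} constructed braids on $2g+1$ strands whose dilatations satisfy $\lambda^g<2+\sqrt3$. They deduced that $\log\lambda(\sB(D,2g+1))$ is comparable to $1/g$, and that the same is true for the set $\sM_{g,\mathrm{hyp}}$ of hyperelliptic mapping classes of genus $g$. Venzke \cite{Ve} gave candidates for even $n$, and Kin and Takasawa \cite{KT} obtained both families from the magic manifold. Tsang and Zeng \cite{TZ} then proved, by a computer-assisted case analysis, that these examples are minimal whenever they satisfy $\lambda^n<14.5$. This left open
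$$
n=10,\ 12,\ 14,\ 18,\ 22,\ 26.
$$
In their range they also found the singularities of the minimizing braids, but left open the problem of listing those braids.

For positive integers $a,b$, let $\lambda_{a,b}$ be the largest real root of
$$
t^{a+b}-2t^a-2t^b+1,
$$
and put
$$
\lambda_n=\min\{\lambda_{a,b}\ :\ \gcd(a,b)=1,\ a+b\le n\}.
$$

\begin{thm}\label{main-thm}
For every $n\ge3$ we have $\lambda(\sB(D,n))=\lambda_n$.
\end{thm}

For $n\le6$ we quote this from \cite{LT}. For $n\ge7$ we give a proof that is independent of \cite{LT} and \cite{TZ}. In that range the minimum is attained at
$$
(a_n,b_n)=\Big(\frac{n-j}2,\frac{n+j}2\Big),\qquad
j=\begin{cases}1&n\text{ odd},\\2&n\equiv0\pmod4,\\4&n\equiv2\pmod4,\end{cases}
$$
except that $(a_{10},b_{10})=(4,5)$. The new values are as follows.
\begin{center}
\begin{tabular}{c|cccccc}
$n$&10&12&14&18&22&26\\ \hline
$(a_n,b_n)$&$(4,5)$&$(5,7)$&$(5,9)$&$(7,11)$&$(9,13)$&$(11,15)$\\
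$\lambda_n$&1.3437&1.2514&1.2226&1.1643&1.1307&1.1087
\end{tabular}
\end{center}

The known examples give a sphere map $\Phi_n$ with dilatation $\lambda_n$. It has $a_n+b_n$ one-pronged singularities, and fixed points with $a_n$ and $b_n$ prongs (Theorem~\ref{examples-thm}).

\begin{thm}\label{unique-thm}
Let $n\ge7$. Modulo the center, the braids in $\sB(D,n)$ with dilatation $\lambda_n$ form exactly four conjugacy classes. They are represented by $\Phi_n$ and $\Phi_n^{-1}$, with $p_\infty$ at either of the two fixed points. The marked points are the one-pronged singularities, together with the other fixed point when $n=10$.
\end{thm}

Let $\sM_0^n$ be the mapping class group of the sphere with $n$ marked points.

\begin{cor}\label{hyp-cor}
We have $\lambda(\sM_0^n)=\lambda_n$ for $n\ge7$, and $\lambda(\sM_{g,\mathrm{hyp}})=\lambda_{2g+2}$ for $g\ge3$.
\end{cor}

The hyperelliptic statement is new for $g=4,5,6,8,10,12$.

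To prove these results we cut the sphere into bigons along the unstable prongs of one fixed point and the stable prongs of another. Such decompositions go back to the Markov partitions of \cite{FLP}. They are closely related to the floral train tracks of \cite{TZ} and the trellises of Collins \cite{Co}. We then shorten the unstable prongs step by step, as in Rauzy induction \cite{Ra}, which Boissy and Lanneau \cite{BL} have also used to bound dilatations from below. Our estimates on directed graphs are in the spirit of \cite{HS,Mc}, and their factors of $2$ correspond to the doubled edges in \cite{TZ}. The main new point is to follow only the distances from the one-pronged singularities to a fixed point. The other singularities then play no role in the estimates.

Section~\ref{prelim-section} contains background and numerical estimates. Section~\ref{flips-section} describes the induction and its effect on distances. The theorems are proved in Section~\ref{proof-section}, and Section~\ref{discussion-section} lists some questions.

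\section{Preliminaries}\label{prelim-section}

We recall some properties of pseudo-Anosov maps (Section~\ref{pA-section}), state the result from which the theorems follow (Section~\ref{examples-section}), and prove an estimate for directed graphs (Section~\ref{graphs-section}).

\subsection{Pseudo-Anosov maps of the sphere}\label{pA-section}

Let $f$ be an orientation preserving pseudo-Anosov map of $S^2$, with one-pronged singularities allowed. Its invariant foliations define a flat structure, in which $f$ multiplies horizontal lengths by the dilatation $\lambda$ and vertical lengths by $1/\lambda$. A regular point is regarded as $2$-pronged. A fixed point is {\it rotated} if $f$ permutes its horizontal prongs nontrivially. The following facts are standard \cite{FLP}.
\begin{description}
\item{(P1)} Every infinite half-leaf is dense. No leaf segment has periodic points at both ends.
\item{(P2)} Suppose a disk has one horizontal side, one vertical side, and two right-angled corners. Then $\sum(2-\nu)=1$, summed over the numbers $\nu$ of prongs at its interior singularities. In particular it contains a one-pronged singularity.
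\item{(P3)} A $\nu$-pronged fixed point has index $1$ if it is rotated, and index $1-\nu$ otherwise. By the Lefschetz formula, $f$ has at least two rotated fixed points.
\end{description}

From now on $p_\infty$ is a fixed point of $f$, and $p_0\ne p_\infty$ is a rotated fixed point. A {\it pole} is a one-pronged singularity other than $p_\infty$, and $m$ is the number of poles. Let $a$ and $b$ be the orders of the permutations that $f$ induces on the horizontal prongs at $p_\infty$ and on the vertical prongs at $p_0$. Thus $b\ge2$.

\subsection{The examples and their dilatations}\label{examples-section}

\begin{thm}[{\cite[Section 3]{KT}}]\label{examples-thm}
For coprime $a,b\ge2$ there is a pseudo-Anosov map $\Phi_{a,b}$ of $S^2$ with dilatation $\lambda_{a,b}$. It has $a+b$ one-pronged singularities, a fixed point with $a$ prongs, and a fixed point with $b$ prongs.
\end{thm}

Put $\Phi_n=\Phi_{a_n,b_n}$ and $\Theta=(2+\sqrt3)^2=13.928\ldots$.

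\begin{lem}\label{numerical-lem}
Let $n\ge7$. The minimum defining $\lambda_n$ is attained only at $\{a,b\}=\{a_n,b_n\}$. If $n\ne10$, then $\lambda_n^{n-1}<\Theta$. If $n\ne10,14$, then $\lambda_n^n<16$. Finally, $\lambda_{14}^{14}<17$, $\lambda_{10}^9<14.3$ and $\lambda_{10}^{10}<19.2$.
\end{lem}

\begin{proof}
The number $L=(a+b)\log\lambda_{a,b}$ solves $\cosh(L/2)=2\cosh(\theta L/2)$, where $\theta=|a-b|/(a+b)$. Hence $\lambda_{a,b}^{a+b}$ is a strictly increasing function of $\theta$, with value $\Theta$ at $\theta=0$.

Let $n\ne10$, $j=b_n-a_n$, and $h=(\log\Theta)/(n-1)$. The inequality $\lambda_{a_n,b_n}^{n-1}<\Theta$ is equivalent to $\cosh(nh/2)>2\cosh(jh/2)$, that is, to
$$
\sqrt3\,\sinh\frac h2>4\sinh\frac{(j+1)h}4\,\sinh\frac{(j-1)h}4 .
$$
This is clear for $j=1$. We have $h<0.38$ if $j=2$, and $h<0.203$ if $j=4$. In both cases the right side is at most $1.05(j^2-1)h^2/4<0.8h$, so the inequality holds. It follows that pairs with $a+b<n$ are not minimal. Among coprime pairs with $a+b=n$, the pair $(a_n,b_n)$ has the least $\theta$.

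For $n=10$, compare $\lambda_{4,5}=1.34372\ldots$ with $\lambda_{3,7}=1.3529\ldots$ and $\Theta^{1/8}=1.389\ldots$. The remaining claims follow from $\lambda_{4,5}^9=14.281\ldots$, $\lambda_{4,5}^{10}=19.190\ldots$, $\lambda_{5,9}^{14}=16.66\ldots$ and $\lambda_{3,5}^8=15.93\ldots$, since $\theta\le1/4$ for $n\ne14$.
\end{proof}

Our results will follow from the next statement.

\begin{thm}\label{tech-thm}
Suppose that
\begin{equation}\label{hypothesis}
n\ge7,\qquad m\le n,\qquad \lambda\le\lambda_n .
\end{equation}
Then $\lambda=\lambda_n$, $\{a,b\}=\{a_n,b_n\}$ and $m=a+b$. The points $p_\infty$ and $p_0$ have $a$ and $b$ prongs, and are the only fixed points. For each ordered pair $(a,b)$ there are at most two such triples $(f,p_\infty,p_0)$, up to orientation preserving conjugacy.
\end{thm}

We assume (\ref{hypothesis}) until this theorem is proved. Call a number {\it excessive} if it is at least
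$$
\min\{19.2,\ 14.3\lambda,\ \Theta\lambda^{4/3}\}.
$$

\begin{lem}\label{excess-lem}
\begin{enumerate}
\item We have $\lambda<2$, and $\lambda^m$ is not excessive.
\item If $\lambda^m\ge16$, then $m=10$ or $14$. If $\lambda^m\ge17$, then $m=10$.
\item The following numbers are excessive:
\begin{gather*}
E_1=(2+\sqrt{3+2\lambda})^2,\qquad E_2=1+4\lambda+8\sqrt{2\lambda},\qquad E_3=(1+2\lambda)(1+4\lambda),\\
E_4=(1+\sqrt8\,\lambda)^2,\qquad E_5=(2\lambda+\sqrt{1+2\lambda^2})^2 .
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
Parts 1 and 2 follow from Lemma~\ref{numerical-lem}. As functions of $\lambda\ge0$, $E_1$ and $E_2$ are positive, increasing and concave, and they exceed $19.21$ at $\lambda=1.343$. So they are at least $\min\{19.2,14.3\lambda\}$. For $\lambda\ge1$ we have $E_3\ge15\lambda$ and $E_4\ge14.6\lambda$. Since $1+2\lambda^2\ge3\lambda^{4/3}$, we also have $E_5\ge\Theta\lambda^{4/3}$.
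\end{proof}

\subsection{Weighted graphs}\label{graphs-section}

We will repeatedly use the following inequalities, for positive coefficients, $u>0$ and $L>1$:
\begin{align}
(\alpha+\beta u)(\gamma+\delta/u)&\ge(\sqrt{\alpha\gamma}+\sqrt{\beta\delta})^2,\label{CS1}\\
\alpha L+\beta L/(L-1)&\ge(\sqrt\alpha+\sqrt\beta)^2.\label{CS2}
\end{align}

A {\it weighted graph} $\Gamma$ is a finite directed graph with a number $s_F>0$ at each vertex $F$ and a weight $w_e\ge1$ on each edge $e$. The weight of a path is the product of the weights of its edges. Put
$$
\Pi(\Gamma)=\prod_F\Big(1+2\sum_{e:F\to F'}w_e\frac{s_{F'}}{s_F}\Big).
$$
Passing to a subgraph does not increase $\Pi$. We need two further properties.
\begin{description}
\item{(G1)} A cycle of length $j$ contributes a factor of at least $3^j$. This is H\"older's inequality.
\item{(G2)} Suppose a path has interior vertices, and these meet no other edges. Replacing it by two parallel edges, each with the weight of the path, does not increase $\Pi$. This follows from $(\alpha+2ws_F)(1+2w's_{F'}/s_F)\ge\alpha+4ww's_{F'}$.
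\end{description}

\begin{lem}\label{graph-lem}
Suppose that $\Gamma$ has at least two vertices, that each vertex has an incoming and an outgoing edge, and that each cycle has weight at least $\lambda$. If $\Pi(\Gamma)$ is not excessive, then one of the following holds.
\begin{description}
\item{(A)} $\Gamma$ has exactly two vertices, a cycle of length two, and at most three edges.
\item{(B)} $\Gamma$ has exactly two cycles, and they are loops at different vertices.
\end{description}
\end{lem}

\begin{proof}
By (G1), disjoint cycles have total length at most two.

Suppose there is a cycle of length two. Every cycle meets it, so every other edge lies on a path that starts and ends on it. If (A) fails, then by (G2) we may reduce to this cycle together with two further edges between its vertices. If these are loops at the same vertex, (\ref{CS1}) gives $\Pi\ge(\sqrt{1+4\lambda}+2\sqrt\lambda)^2\ge E_1$. In the other cases it gives at least
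$$
\min\{25,\ (\sqrt3+\sqrt8)^2,\ (1+\sqrt{12})^2\}>19.9 .
$$

Now suppose all cycles are loops. Following edges forward and backward, we find loops at two different vertices. A third loop would give $\Pi\ge27$ or $\Pi\ge E_3$.
\end{proof}

\section{Faces and flips}\label{flips-section}

In Sections~\ref{states-section} and \ref{moves-section} we describe $f$ by a periodic sequence of moves on a decomposition of the sphere. In Sections~\ref{sizes-section} and \ref{chains-section} we use these moves to bound $\lambda^m$ from below.

\subsection{States}\label{states-section}

Let $H$ be a union of nondegenerate initial segments of all the horizontal prongs at $p_\infty$. Let $V$ be such a union for the vertical prongs at $p_0$. The outer endpoints of the segments are called {\it $H$-tips} and {\it $V$-tips}. The pair $(H,V)$ is a {\it state} if each tip is an interior point of a segment of the other family, and $H$ and $V$ meet nowhere else. In a state, $H$ determines $V$. The components of the complement of $H\cup V$ are the {\it faces}.

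\begin{lem}\label{faces-lem}
Each face of a state is a disk with one horizontal side, one vertical side and two right-angled corners, and so contains a pole. Faces and tips alternate in a cyclic order around $H$, and there are at least three of each.
\end{lem}

\begin{proof}
The graph $H\cup V$ is connected, so the faces are disks. If there are $N$ tips, the graph has $N+2$ vertices and $2N$ edges, and hence $N$ faces. Each tip gives two corners. Each face has a positive even number of corners, so it has exactly two. Going once around $H$ we meet each tip once, and the tips cut this circuit into the horizontal sides. Finally $N\ge a+b\ge3$.
\end{proof}

\begin{lem}\label{nested-lem}
There is a state with $f^{-1}(H)\subset H$.
\end{lem}

\begin{proof}
Let $H^0$ consist of the segments of length $1$. Extend each vertical prong at $p_0$ to its first point on $H^0$, obtaining $V$. Then prolong each segment of $H^0$ strictly, to its next point on $V$, obtaining $H$. By (P1) this is a state. Since $f(H^0)\supset H^0$, we have $f(V)\subset V$. So the tips of $f(H)$ lie on $V$ and strictly beyond $H^0$. Hence $f(H)\supset H$.
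\end{proof}

\subsection{Flips}\label{moves-section}

Choose a segment of $H$ that contains a $V$-tip. Let $O$ be the outermost $V$-tip on it, and let $\zeta$ be the part of the segment beyond $O$. Two faces have a corner at the outer end of $\zeta$. One of them, $B$, has $\zeta$ as its horizontal side. Call the other $A$.

Remove $\zeta$ from $H$, and prolong $V$ through $O$ by a segment $\eta$ until it meets $H$ again. We obtain a new state, and call this move a {\it flip}. It destroys $A$ and $B$ and creates two faces. One of these, $B'$, has vertical side $\eta$. The vertical side of the other, $A'$, consists of the vertical side of $A$, that of $B$, and $\eta$, in this order. No other face changes. The flip exchanges an $H$-tip $\mathsf h$ with an adjacent $V$-tip $\mathsf v$:
$$
A\ \mathsf h\ B\ \mathsf v\ \longrightarrow\ A'\ \mathsf v\ B'\ \mathsf h
\qquad\text{or}\qquad
\mathsf v\ B\ \mathsf h\ A\ \longrightarrow\ \mathsf h\ B'\ \mathsf v\ A' .
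$$
We call the first a {\it right flip} and the second a {\it left flip}. We write $A_c$, $B_c$, and so on, when the flip $c$ needs to be named.

The segment $\eta$ starts and ends in $A$, so it crosses $\zeta$ an even number $2k$ of times, not counting $O$. If $k=0$, the flip is {\it simple}, and then $B'\subsetneq A$ and $B\subsetneq A'$. Otherwise it is a {\it crossing flip}.

Exchanging the roles of $H$ and $V$ and reversing time turns a flip into a flip, with $(A,B,\zeta)$ and $(A',B',\eta)$ interchanged. We refer to this symmetry as {\it duality}.

\begin{lem}\label{connect-lem}
If $(H,V)$ and $(H',V')$ are states and $H'\subset H$, then finitely many flips lead from the first to the second.
\end{lem}

\begin{proof}
We have $V\subset V'$. If $H'\ne H$, some tip of $H'$ is interior to $H$. The segment of $V'$ through this tip contains a segment of $V$, whose tip lies on $H$ but not in the interior of $H'$. A flip on that segment of $H$ therefore gives a state whose horizontal part still contains $H'$. All the new tips lie in the finite set $V'\cap H$, so the process ends at $H'$.
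\end{proof}

Choose flips leading from the state of Lemma~\ref{nested-lem} to its image under $f^{-1}$. Let $r$ be their number, and place them at distinct times in $(0,1)$. Extend the sequence to all times so that the state at time $t+1$ is the image under $f^{-1}$ of the state at time $t$. The segments of $H$ shrink to $p_\infty$ as $t\to\infty$, and those of $V$ shrink to $p_0$ as $t\to-\infty$. So every face is created by some flip and destroyed by a later one.

We now lift everything to the universal cover of $S^2\setminus\{p_0,p_\infty\}$, completed by the two points. At each time, faces and tips alternate along a line. The lifts of the powers of $f$ form a group $G\cong\mathbb Z^2$, which acts freely on faces and on flips, with $r$ orbits of flips. Images under $G$ are called {\it translates}. If $\psi\in G$ lifts $f^{-j}$, put $\tau(\psi)=j$. Then $\psi$ adds $\tau(\psi)$ to time and multiplies horizontal lengths by $\lambda^{-\tau(\psi)}$. It preserves area.

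We follow each tip through time, and call its history a {\it wire}. Two wires cross at each flip, and each wire has infinitely many flips in both time directions. The stabilizer of any $H$-wire is generated by an element $x$ with $\tau(x)=a$. The stabilizer of any $V$-wire is generated by an element $y$ with $\tau(y)=b$.

\subsection{Sizes and gains}\label{sizes-section}

The {\it length} of a path will mean its measure transverse to the vertical foliation, so that vertical segments have length zero. Given a state, let $\dist(P,Q)$ be the infimum of the lengths of paths from $P$ to $Q$ that do not cross $H$. Paths may run along $V$. The {\it size} of a pole $P$ is
$$
\ell(P)=\dist(P,p_0)>0 .
$$
It is the distance from $P$ to the vertical side of its face. For poles in different faces, $\dist(P,Q)=\ell(P)+\ell(Q)$. Distances and sizes do not increase with time. We write $\ell_c^-$ and $\ell_c^+$ for sizes just before and just after a flip $c$.

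An {\it incidence} is a pair $(c,P)$, where $P$ is a pole in a face destroyed by $c$. Its {\it gain} is $\ell_c^-(P)/\ell_c^+(P)\ge1$. In one unit of time, the product of the sizes of the $m$ poles on the sphere is divided by $\lambda^m$. Therefore
\begin{equation}\label{gain-eqn}
\lambda^m=\text{the product of the gains over all $G$-orbits of incidences.}
\end{equation}

The {\it ray} of a pole is its vertical prong, up to the first point on $H$. It lies in the face of the pole. An {\it excursion} is an arc in a face with both ends on the vertical side. It {\it encloses} whatever it separates from the horizontal side. An excursion that encloses a pole $Q$ meets the ray of $Q$, and so has length at least $2\ell(Q)$.

At a simple flip, we say that the poles in $B'$ {\it win} and that the poles in $B$ {\it lose}.

\begin{lem}\label{simple-lem}
If $P$ wins and $Q$ loses at a simple flip, then
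$$
\ell^-(P)\ge\ell^+(P)+2\ell^+(Q).
$$
\end{lem}

\begin{proof}
An arc in $A$ from the vertical side to $P$ must cross $\eta$. Up to the first crossing it is an excursion in $A'$. This excursion misses $B$, and the vertical side of $B$ lies between its ends, so it encloses $B$. The rest of the arc has length at least $\ell^+(P)$.
\end{proof}

At a crossing flip, $\zeta$ and $\eta$ cut $A\cup B$ into {\it regions}. A {\it lens} is a region bounded by one arc of $\zeta$ and one arc of $\eta$. By (P2), each lens contains a pole.

\begin{lem}\label{crossing-lem}
The product of the gains at a crossing flip is at least $\Theta$, and is greater than $20$ if $k\ge2$. If $k=1$, there are two lenses, one in $A\cap A'$ and one in $B\cap B'$. For any poles $P_1,P_2$ in these respective lenses, and any pole $P$ in $B'$,
\begin{equation}\label{k1-eqn}
\ell^-(P_1)\ge3\ell^+(P_1)+2\ell^+(P_2),\qquad \ell^-(P)\ge\ell^+(P)+2\ell^+(P_1).
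\end{equation}
\end{lem}

\begin{proof}
Starting from $O$, the segment $\zeta$ consists of $2k+1$ excursions, lying alternately in $A'$ and $B'$. The last one encloses the first. An innermost one bounds a lens, so each of them encloses a lens. Dually, each arc of $\eta$ in $A$ or $B$ cuts off a lens from the vertical side of that face. For $k=1$ this gives the stated description of the lenses.

Let $P$ be a pole in $A$ or $B$. Its {\it depth} is the number of arcs of $\eta$ that separate it from the vertical side of this old face. A path from that side to $P$ crosses these arcs in order. Moving along the other arcs of $\eta$ costs nothing, so we may assume that it crosses no others. The path then consists of excursions, as many as the depth, followed by a piece of length at least $\ell^+(P)$. The excursions lie alternately in $A'$ and $B'$, beginning with $A'$. Each joins two different vertical sides of a region. So an endpoint of an arc of $\zeta$ lies between its ends, and it encloses a lens. Poles in $B'$ have odd depth, and poles in the lenses of $A'$ have positive even depth. This proves (\ref{k1-eqn}) when $k=1$.

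For general $k$, let $P_1$ and $P_2$ have the least new sizes, $z_1$ and $z_2$, among the poles in the lenses of $A'$ and of $B'$ respectively. Then
\begin{equation}\label{basic-eqn}
\ell^-(P_1)\ge3z_1+2z_2,\qquad \ell^-(P_2)\ge2z_1+z_2 .
\end{equation}
By (\ref{CS1}), the product of these two gains is at least $\Theta$.

Now let $k\ge2$. Suppose first that $P_1$ and $P_2$ are the only poles in lenses. Then $A$ and $B$ contain one lens each, and the pole in the lens of $A$ has depth $k+1\ge3$. So $\ell^-(P_1)\ge5z_1+4z_2$ or $\ell^-(P_2)\ge4z_1+3z_2$, and the product exceeds $25$.

Otherwise, let $Q$ have the greatest new size $z$ among the other poles in lenses. Let $\Omega$ be the region across the horizontal side of the lens containing $Q$. Two vertical sides of $\Omega$ adjoin that side, one on either side of the lens. Paths from the vertical side of the old face enter $\Omega$ through one particular vertical side of $\Omega$. An excursion from there to a suitable one of the two adjoining sides encloses $Q$. Beyond that side there is a lens, so this excursion occurs in the path to some pole $P$ in a lens.

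If $P\ne P_1,P_2$, the gain of $P$ is at least $3$, and the product is at least $3\Theta$. If $P$ is $P_1$ or $P_2$, its bound in (\ref{basic-eqn}) can be replaced by a bound $\alpha+2z$, with $\alpha\ge0$, that is at least as large. The gain of $Q$ is at least $1+2z_1/z$, and
$$
(\alpha+2z)(1+2z_1/z)\ge\alpha+2z+4z_1 .
$$
So we may add $4z_1$ to one of the bounds in (\ref{basic-eqn}). The product is then at least $(\sqrt7+2)^2>20$.
\end{proof}

By (\ref{gain-eqn}) and Lemma~\ref{excess-lem}, there is at most one orbit of crossing flips, and it has $k=1$.

\subsection{Chains}\label{chains-section}

A {\it turning face} is a face that is $B'$ for a simple flip creating it and $B$ for a simple flip destroying it. We call it {\it right} or {\it left} according to the first flip. Its $H$-corner cannot move without destroying it. If its $V$-corner were replaced by an $H$-tip, it could no longer be the face $B$ of a flip. So the two flips exchange the same two tips, in opposite directions.

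Start from a simple flip $c$ and the face $B'_c$. If this face is $A$ for a simple flip, pass to the smaller face $B'$ of that flip, and repeat. Faces have only finitely many different areas, so we stop, either at a turning face or at a face destroyed by a crossing flip. We say that $c$ {\it leads forward} to that face. Dually, starting from $B_c$, the flip $c$ {\it leads backward} to a turning face or to a face created by a crossing flip.

Choose a pole $P_F$ in each turning face $F$, equivariantly. It wins at every flip that leads forward to $F$, and then loses at every flip that leads backward to $F$. These are consecutive incidences of $P_F$, and we call them the {\it chain} $F$.

For a crossing flip $c$, choose $P_1,P_2$ as in Lemma~\ref{crossing-lem} and form two {\it special} chains. The first consists of $(c,P_1)$, the wins of $P_1$ at the flips leading forward to $A_c$, and its losses at the flips leading backward to $A'_c$. The second is defined in the same way from $P_2$, $B_c$ and $B'_c$.

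No incidence lies in two chains. At each simple flip exactly one chain wins and exactly one loses. Give each chain $F$ a time $t_F$, equivariantly: a time at which its turning face exists, or the time of its crossing flip. Let $s_F$ be $\lambda^{t_F}$ times the size of its pole at the end of the chain. This number is invariant under $G$.

Define a weighted graph $\Gamma$ whose vertices are the orbits of chains. For each orbit of simple flips, draw an edge from the winning chain $F$ to the losing chain $F'$, with weight $\lambda^{t_F-t_{F'}}>1$. If there are special chains $1$ and $2$, add edges $1\to1$, $1\to2$ and $2\to1$ of weight one. Each vertex has an incoming and an outgoing edge. A cycle lifts to a path from a chain to a translate of it. So a cycle that uses a simple flip has weight $\lambda^T$ for a positive integer $T$.

\begin{prop}\label{chain-prop}
We have $\lambda^m\ge\Pi(\Gamma)$.
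\end{prop}

\begin{proof}
At each of its incidences, the pole of a chain is at least as large as at the end of the chain. Apply Lemma~\ref{simple-lem} and (\ref{k1-eqn}) along a chain $F$. They show that its initial size is at least its final size plus twice the final size of the target of each outgoing edge. So the product of the gains along $F$ is at least the factor of $F$ in $\Pi(\Gamma)$. Now use (\ref{gain-eqn}).
\end{proof}

The same proof applies if a chain is prolonged backward through incidences that belong to no other chain. Each additional win then gives an additional outgoing edge.

\section{The least dilatation}\label{proof-section}

Section~\ref{crossing-section} proves Theorem~\ref{tech-thm} when there is a crossing flip. Sections~\ref{simple-section} and \ref{two-section} show that there must be one. The results of the introduction are deduced in Section~\ref{conclusion-section}.

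\subsection{A crossing flip}\label{crossing-section}

\begin{prop}\label{crossing-prop}
If there is a crossing flip, then the conclusions of Theorem~\ref{tech-thm} hold.
\end{prop}

\begin{proof}
Suppose there is also a simple flip. Then $\Gamma$ has a cycle that misses the special vertices, or a path of edges from simple flips that starts and ends at special vertices. In the first case $\Pi(\Gamma)\ge3\Theta$. In the second, (G2) lets us replace the path by one edge. A loop at $1$ has weight at least $\lambda$, and (\ref{CS1}) gives $\Pi(\Gamma)\ge E_1$. Any other edge gives $\Pi(\Gamma)\ge(\sqrt3+\sqrt8)^2>20$. All these bounds are excessive. Hence $r=1$.

Let $c$ be a flip. All flips have the same direction, so each $H$-wire crosses each $V$-wire exactly once. The wires form a grid, in which the flips following $c$ on its two wires are $xc$ and $yc$. Therefore $x$ and $y$ generate $G$, and $\gcd(a,b)=1$. The wires of each kind form a single orbit, so $p_\infty$ has $a$ prongs and $p_0$ has $b$ prongs. The face $B'$ is destroyed by $xc$, and the face $A'$ by $yc$:
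$$
B'=xA,\qquad A'=yB .
$$

Let $P_1,P_2$ be as in Lemma~\ref{crossing-lem}, with new sizes $z_1,z_2$. The pole $xP_1$ lies in $B'$, and $\ell_c^+(xP_1)=\lambda^{-a}\ell_c^-(P_1)$. If $xP_1\ne P_2$, then by (\ref{k1-eqn}) the product of the gains of $P_1$, $xP_1$ and $P_2$ at $c$ is at least
$$
\frac{\ell_c^-(P_1)+2\lambda^az_1}{z_1}\Big(1+\frac{2z_1}{z_2}\Big)
\ge\Big(3+2\lambda+\frac{2z_2}{z_1}\Big)\Big(1+\frac{2z_1}{z_2}\Big)\ge E_1 .
$$
So $xP_1=P_2$. By duality, $y^{-1}P_1=P_2$. Now (\ref{k1-eqn}) becomes
\begin{equation}\label{magic-eqn}
\lambda^az_2\ge3z_1+2z_2,\qquad\lambda^bz_1\ge2z_1+z_2 .
\end{equation}
Thus $(\lambda^a-2)(\lambda^b-2)\ge3$, with both factors positive. This says that $\lambda\ge\lambda_{a,b}$.

The sphere has $a+b$ faces, so $a+b\le m\le n$. By Lemma~\ref{numerical-lem}, $\lambda=\lambda_{a,b}=\lambda_n$ and $\{a,b\}=\{a_n,b_n\}$. In particular $a,b\ge3$ and $n\le a+b+1$. At any time, $a$ of the faces on the sphere are images of $B'$, and $b$ are images of $A'$. So each face contains exactly one pole, and $m=a+b$.

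By (P1), a third fixed point would lie inside a face at all times. Consider a lift of it. The successive flips that destroy its face differ by $x$ or $y$, so they are at least three units of time apart. But the lift is fixed by some $\psi$ with $\tau(\psi)=1$, a contradiction.

It remains to count the maps. By (P2), the pole is the only singularity in its face. So each face is the quotient of a rectangle by a half turn, and is determined by its side lengths. Equality holds in (\ref{magic-eqn}), and this fixes the ratio of the horizontal sides of $A'$ and $B'$. By duality the ratio of their vertical sides is also fixed. All faces are translates of these two, and their order at each time is read from the grid. Each segment of $H$ is the union of the horizontal sides of the faces $B$ of its future flips, and dually for $V$. This determines the gluing of the faces. So the flat surface and the map $f$ are determined, up to rescaling the two directions, by $a$, $b$ and the direction of $c$.
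\end{proof}

\subsection{Simple flips}\label{simple-section}

In this section and the next we assume that all flips are simple, and derive a contradiction. The graph $\Gamma$ now has $r$ edges.

\begin{lem}\label{lastwin-lem}
Let $c^-$ and $c$ be consecutive flips of an $H$-tip, with $c^-$ a right flip. Let $P$ be a pole in the face to the left of this tip just before $c$. Then the latest win of $P$ before $c$ was at a right flip, and $P$ has not lost at a right flip since. The same holds with left and right interchanged.
\end{lem}

\begin{proof}
We use induction on the number of flip times between $c^-$ and $c$. Just after $c^-$, the face is $B'_{c^-}$. All its poles have just won, and its left corner is a $V$-tip. While our tip rests, the face on its left can change only as follows. The next $H$-tip on the left becomes its left corner by a right flip, and then makes a left flip. The poles of the resulting face either were there before and have neither won nor lost, or have just lost at this left flip. The induction hypothesis applies to the latter poles. The left corner is again a $V$-tip, and the argument repeats.
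\end{proof}

There is at least one turning face, say a right one. Its $H$-wire has flips in both directions, and hence has a left flip followed by a right flip $c$. By Lemma~\ref{lastwin-lem}, the chain that loses at $c$ comes from a left turning face. So turning faces of both kinds exist. In particular $\Gamma$ has at least two vertices, and Lemma~\ref{graph-lem} applies to it.

\begin{lem}\label{noB-lem}
The graph $\Gamma$ does not satisfy (B).
\end{lem}

\begin{proof}
Suppose it does. Let $F$ and $F^*$ carry the loops, labeled so that the loop is the only edge leaving $F$. Then the chain $F$ wins only once, at the flip $c$ that creates its turning face. Say $c$ is a right flip. The chain that loses at $c$ is a translate of $F$. So every pole in the face $F$ loses at a right flip before it wins again.

Let $c^-$ be the preceding flip of the same $H$-tip. The latest win of the chain that loses at $c$ was at a right flip. By Lemma~\ref{lastwin-lem}, $c^-$ is therefore a right flip. The flip after $c$ on this wire is a left flip, so $r\ge3$. Hence $\Gamma$ has an edge that is not a loop, and every vertex lies on a path from $F^*$ to $F$.

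By Lemma~\ref{lastwin-lem} again, $P_F$ has a previous win at a right flip $c'$, and does not lose at a right flip between $c'$ and $c$. So $c'$ is not a translate of $c$. There are two cases.

If $(c',P_F)$ belongs to no chain, then neither do the later incidences of $P_F$ before $c$. Prolong the chain $F$ back to $c'$. The new edge, followed by a path to $F$, gives a third cycle.

Otherwise $(c',P_F)$ is the last win of a chain $F'$. This chain comes from a right turning face and is not a translate of $F$. Join $F'$ and $F$ into one chain, still called $F$, that ends where $F$ did. Edges leaving $F'$ now leave $F$, and a loop at $F'$ becomes a loop at $F$. Discard the other edges entering $F'$. A path from $F'$ to $F$ now becomes a third cycle. If $F'=F^*$, we choose this path to pass through a left turning face.

In both cases the three cycles form a weighted graph with at least two vertices, whose cycles have weight at least $\lambda$, and for which $\Pi\le\lambda^m$. It satisfies neither (A) nor (B). This contradicts Lemma~\ref{graph-lem}.
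\end{proof}

So (A) holds. There is one orbit of turning faces of each kind, and $r=2$ or $3$.

\begin{lem}\label{three-lem}
We have $r\ne3$.
\end{lem}

\begin{proof}
Suppose $r=3$. By symmetry, assume there is just one orbit of left flips, and let $c_2$ be a left flip. It destroys a turning face created by a right flip $c_1$, and creates a turning face destroyed by a right flip $c_3$. These three flips are consecutive on both of their wires.

If $c_3$ were a translate of $c_1$, these two wires would cross only each other, and $x=y$. The two wires of a flip in the third orbit would then cross repeatedly, always in the same direction, which is impossible. So $c_1,c_2,c_3$ represent all three orbits. The next flips on the $H$-wire are $xc_1,xc_2,xc_3$, and the next on the $V$-wire are $yc_1,yc_2,yc_3$.

A chain therefore passes from one such triple to another only by $x$ or $y$. If $a\ge2$, every cycle in $\Gamma$ has weight at least $\lambda^2$. The third edge is either a loop or parallel to another edge, and (\ref{CS1}) gives $\Pi(\Gamma)\ge E_5$ or $\Pi(\Gamma)\ge E_4$.

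Now let $a=1$. Since $b\ge2$, the flip $xc_3$ precedes $yc_1$. Hence $B'_{c_3}=A_{xc_1}$ and $A'_{xc_1}=A_{xc_3}$. Let $P$ be the chosen pole of the turning face created by $x^2c_1$. Then
$$
P\in A_{x^2c_1}=B'_{xc_3}\subset A_{xc_3}=A'_{xc_1},
$$
so $P$ lies in $B_{xc_1}$ or in $A_{xc_1}$. The pole $x^{-1}P$ wins at $xc_1$. If $P$ loses there, then
$$
\lambda\,\ell^-_{x^2c_1}(P)=\ell^-_{xc_1}(x^{-1}P)\ge2\ell^+_{xc_1}(P)\ge2\ell^-_{x^2c_1}(P),
$$
contrary to $\lambda<2$. So $P\in A_{xc_1}=B'_{c_3}$, and $P$ wins at $c_3$. The chain that wins at $c_3$ has pole $x^{-1}P$, which is different from $P$. We may therefore prolong the chain of $P$ back to $c_3$. This gives a fourth edge, contrary to Lemma~\ref{graph-lem}.
\end{proof}

\subsection{Two flips per period}\label{two-section}

The remaining case is $r=2$. Here the graph $\Gamma$ is not enough, and we also use the order of the poles. Order them from left to right by the endpoints of their rays on the circuit around $H$. This agrees with the order of the faces.

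We say that $P$ {\it overtakes} $Q$ at a flip if, in the old face of $P$, the new ray of $Q$ separates $P$ from the vertical side. In that case
\begin{equation}\label{overtake-eqn}
\ell^-(P)\ge\ell^+(Q)+\dist^+(Q,P).
\end{equation}
A pole is not overtaken at a flip at which it wins, because its ray does not change.

\begin{lem}\label{overtake-lem}
If two poles change order at a flip, then one overtakes the other.
\end{lem}

\begin{proof}
Suppose that neither of $P,Q$ overtakes the other. Among the arcs of the new ray of $P$ that separate $P$ from the vertical side of its old face, take the one nearest that side. If there is none, take the old ray. Do the same for $Q$. The two arcs cut off disjoint sets containing $P$ and $Q$. They can be reached from $p_0$ by disjoint paths that otherwise miss the old $H$ and both new rays. These paths leave $p_0$ in the old order of $P$ and $Q$. They remain disjoint when continued along the new rays, so they also leave $p_0$ in the new order.
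\end{proof}

\begin{prop}\label{two-prop}
We have $r\ne2$.
\end{prop}

\begin{proof}
Suppose $r=2$. Every flip creates a turning face. So the wires come in pairs, and the two wires of a pair cross alternately to the right and to the left. Hence $x=y$ and $a=b\ge2$. Put $X=\lambda^a\ge\lambda^2$. The graph $\Gamma$ is a cycle of weight $X$, so
\begin{equation}\label{base-eqn}
\lambda^m\ge(1+2\sqrt X)^2 .
\end{equation}

If a turning face contains two poles, both win when it is created. Use both of their chains, and use the larger pole as the loser at the next flip. For some $u>0$ this gives
$$
\lambda^m\ge(1+2u)^2(1+2X/u)\ge(1+4u)(1+2X/u)\ge E_4 .
$$
So each turning face contains exactly one pole.

Between two adjacent pairs of wires there is, at each time, one {\it big} face. Follow it through time. It undergoes right and left flips alternately, and at each of them one pole enters and one leaves. So it always contains the same number $N-1\ge1$ of poles. The sphere has $a$ big faces and $a$ turning faces. Thus $m=aN$ and $\lambda^m=X^N$.

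If $N=2$ or $3$, then (\ref{base-eqn}) gives $\lambda^m>33$ or $\lambda^m>17$ respectively. Both contradict Lemma~\ref{excess-lem}, the second because $3$ divides $m$. If $X>2$, then $N=4$ gives $\lambda^m>16$ with $m$ divisible by $4$, and $N\ge5$ gives $\lambda^m>32$. These are also impossible. Hence
$$
X\le2 .
$$

\medskip\noindent{\it Notation.}
Number the flips of the big face by the integers, with the right flips even, and call them steps. Poles enter and leave on the right at even steps, and on the left at odd steps. Let $Q_j$ be the pole that enters at step $j$. It leaves at some later step $j+d_j$, since otherwise its translates would accumulate in the face. The number $d_j$ depends only on the parity of $j$. Only one pole leaves at each step, so $d_0\equiv d_1\pmod2$. Counting the poles in the face gives $(d_0+d_1)/2\le N-1$.

Let $u_j$ and $\ell_j$ be the sizes of $Q_j$ just before and after step $j$. Let $e_j$ and $o_j$ be the sizes of the leaving pole just before and after step $j$. All four are divided by $X$ when $j$ increases by $2$. Since sizes do not increase, and by Lemma~\ref{simple-lem},
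\begin{equation}\label{step-eqn}
u_j\ge\ell_j\ge e_{j+d_j},\qquad e_j\ge o_j+2\ell_j .
\end{equation}

The turning face created at step $0$ is destroyed by the translate of step $1$ under some $\psi\in G$. That translate creates the face destroyed at step $2$. Both step $1$ and its translate occur between steps $0$ and $2$, so $|\tau(\psi)|\le a-1$. Put $\mu=\lambda^{\tau(\psi)}$ and $\kappa=X/\mu$. Then
\begin{equation}\label{twist-eqn}
u_1=\mu o_0,\qquad u_0=\kappa o_1,\qquad\kappa\ge\lambda,\qquad\mu X\ge\lambda .
\end{equation}
Shifting the numbering by one, and interchanging left and right, replaces $\mu$ by $1/\mu$.

\medskip\noindent{\it Case 1: $d_0$ and $d_1$ are even.}
Put $Z_j=X^{d_j/2}$. By (\ref{step-eqn}),
$$
Z_0e_{d_0}=e_0\ge o_0+2e_{d_0}.
$$
So $(Z_0-2)e_{d_0}\ge o_0$. In particular $Z_0>2\ge X$, and $d_0\ge4$.

The pole $Q_2$ is to the right of $Q_0$ before step $2$, and to its left after step $d_0$. So one overtakes the other at one of the steps $2,\dots,d_0$. Their distance $\Delta$ just after that step is at least their distance after step $d_0$, when they lie in different faces. Hence $\Delta\ge o_{d_0}+e_{d_0+2}$. Note also that $2e_{d_0+2}\ge e_{d_0}$, because $X\le2$.

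If $Q_0$ overtakes $Q_2$, then (\ref{overtake-eqn}) gives
$$
\ell_0\ge e_{d_0+2}+\Delta\ge o_{d_0}+e_{d_0}\ge(2o_0+2\ell_0)/Z_0 .
$$
If $Q_2$ overtakes $Q_0$, then $u_2\ge e_{d_0}+\Delta\ge2e_{d_0+2}$, so $u_0\ge2e_{d_0}$. Either way, $(Z_0-2)u_0\ge2o_0$. Likewise $(Z_1-2)u_1\ge2o_1$. By (\ref{twist-eqn}), $(Z_0-2)(Z_1-2)\ge4/X$. Therefore
$$
\lambda^m\ge XZ_0Z_1\ge X(2+2/\sqrt X)^2\ge4(1+\lambda)^2\ge16\lambda,
$$
which is excessive.

\medskip\noindent{\it Case 2: $d_0$ and $d_1$ are odd.}
Put
$$
L_0=\kappa X^{(d_0-1)/2},\qquad L_1=\mu X^{(d_1+1)/2},
$$
so that $L_0L_1=X^{(d_0+d_1)/2+1}\le\lambda^m$. Let $e$ and $e'$ be the sizes of $Q_0$ and $Q_1$ just before they leave. By (\ref{twist-eqn}), their sizes just after they leave are $o=u_0/L_0$ and $o'=u_1/L_1$. Put $\gamma=(e_1-o_1)/2$. Then (\ref{step-eqn}) gives $u_0\ge\ell_0\ge e$, $u_1\ge\ell_1\ge e'$, $\gamma\ge\ell_1$, and
\begin{equation}\label{odd-eqn}
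L_0e=u_0+2\kappa\gamma,\qquad L_1e'\ge u_1+2\mu\ell_0 .
\end{equation}
In particular
$$
(L_0-1)e\ge2\kappa\gamma,\qquad(L_1-1)e'\ge2\mu\ell_0 .
$$
So $L_0,L_1>1$ and $(L_0-1)(L_1-1)\ge4X$. Hence $L_0L_1\ge9>X^2$, and $d_0,d_1$ are not both $1$. After shifting the numbering if necessary, we may assume that $d_0\ge3$, and that $d_1=1$ or $\mu\ge1$.

The pole $Q_1$ is to the left of $Q_0$ before step $1$, and to its right as soon as one of them has left. So one overtakes the other in between. As in Case 1, their distance $\Delta$ just after that step satisfies
$$
\Delta\ge o+e'\ \text{ if $Q_0$ leaves first},\qquad\Delta\ge o'+e\ \text{ if $Q_1$ leaves first}.
$$
If $Q_0$ overtakes $Q_1$, then $\ell_0\ge e'+\Delta$. If $Q_1$ overtakes $Q_0$, we claim that
\begin{equation}\label{tripod-eqn}
u_1\ge e+\Delta,\qquad2\gamma\ge e+e'+\Delta .
\end{equation}
The first inequality is (\ref{overtake-eqn}). If the overtaking happens after step $1$, the second follows by adding $\ell_1\ge e+\Delta$ and $\ell_1\ge e'$. If it happens at step $1$, the new ray of $Q_0$ passes through the face $B$ of that step. The excursion in the proof of Lemma~\ref{simple-lem} encloses $B$, so it meets the rays of both $Q_0$ and $Q_1$. Its length is then at least $e+\Delta+e'$, which proves the claim.

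There are four possibilities. In each we bound $L_0L_1$ by (\ref{CS2}).

\smallskip
(a) {\it $Q_0$ overtakes and leaves first.} Then $d_1\ge d_0\ge3$, so $\mu\ge1$. From $\ell_0\ge2e'+\ell_0/L_0$ we get
$$
L_1\ge1+\frac{4\mu L_0}{L_0-1}.
$$
Thus $L_0L_1\ge5L_0+4L_0/(L_0-1)\ge(\sqrt5+2)^2>17.9$. By Lemma~\ref{excess-lem}, $m=10$, and so $\lambda>1.33$. But also $\mu L_0=X^{(d_0+1)/2}\ge\lambda^4$, which gives $L_0L_1\ge(1+2\lambda^2)^2>20$.

\smallskip
(b) {\it $Q_0$ overtakes and $Q_1$ leaves first.} Then $\ell_0\ge e+e'$, and (\ref{odd-eqn}) gives $(L_0-1)\ell_0\ge(L_0+2\kappa)e'$. Hence
$$
L_1\ge1+\frac{2\mu L_0+4X}{L_0-1},
$$
and
$$
L_0L_1\ge(\sqrt{1+2\mu}+\sqrt{4X+2\mu})^2\ge1+4\sqrt X+4X+8\mu\ge E_2 .
$$

\smallskip
(c) {\it $Q_1$ overtakes and leaves first.} By (\ref{tripod-eqn}), $(L_1-1)o'\ge2e$ and $2\gamma\ge2e+e'+o'$. By (\ref{odd-eqn}), $e'\ge o'+2\mu e/L_1$. Hence
$$
L_0\ge1+2\kappa+\frac{4\kappa}{L_1-1}+\frac{2X}{L_1},
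$$
and
$$
L_0L_1\ge(\sqrt{1+2\lambda}+2\sqrt\lambda)^2+2\lambda^2\ge(6+6\sqrt2)\lambda>14.3\lambda .
$$

\smallskip
(d) {\it $Q_1$ overtakes and $Q_0$ leaves first.} By (\ref{tripod-eqn}), $u_1\ge e+e'$ and $2\gamma\ge e+2e'$. By (\ref{odd-eqn}), $(L_1-1)e'\ge(1+2\mu)e$. Hence
$$
L_0\ge1+\kappa+\frac{2\kappa+4X}{L_1-1},
$$
and
$$
L_0L_1\ge(\sqrt{1+\lambda}+\sqrt{2\lambda+4\lambda^2})^2\ge(8+4\sqrt3)\lambda>14.3\lambda .
$$

\smallskip
In every case $\lambda^m$ is excessive, contrary to Lemma~\ref{excess-lem}.
\end{proof}

\subsection{Conclusion}\label{conclusion-section}

\begin{proof}[Proof of Theorem~\ref{tech-thm}]
By Lemmas~\ref{noB-lem} and \ref{three-lem} and Proposition~\ref{two-prop}, not all flips are simple. Apply Proposition~\ref{crossing-prop}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main-thm} and \ref{unique-thm}]
For $n=3,4,5,6$, the minima in \cite[Theorem 1.1]{LT} are $\lambda_{1,2}$, $\lambda_{1,3}$, $\lambda_{2,3}$ and $\lambda_{2,3}$. These are the numbers $\lambda_n$.

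Let $n\ge7$. The markings of $\Phi_n^{\pm1}$ described in Theorem~\ref{unique-thm} give braids on $n$ strands with dilatation $\lambda_n$. Conversely, let $f$ be the pseudo-Anosov representative of a braid on $n$ strands with $\lambda\le\lambda_n$. By (P3) we can choose a rotated fixed point $p_0\ne p_\infty$. All poles are marked points, so $m\le n$. Theorem~\ref{tech-thm} gives $\lambda=\lambda_n$, which proves Theorem~\ref{main-thm}.

If $n\ne10$, the marked points are exactly the poles. If $n=10$, there is one more marked point. It is fixed, so it is $p_0$. There are two choices for the ordered pair $(a,b)$, and at most two conjugacy classes for each. The maps $\Phi_n$ and $\Phi_n^{-1}$ rotate the prongs at $p_0$ by opposite rotations of order $b\ge3$. So they are not conjugate, and they account for both classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyp-cor}]
Given a pseudo-Anosov element of $\sM_0^n$, use (P3) to choose $p_\infty$ and $p_0$. Then $m\le n$, so $\lambda\ge\lambda_n$ by Theorem~\ref{tech-thm}. The map $\Phi_n$ gives equality. Hyperelliptic pseudo-Anosov maps of genus $g$ are the lifts of pseudo-Anosov maps of the sphere with $2g+2$ marked points \cite[Section 9.4]{FM}, and lifting preserves the dilatation.
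\end{proof}

\section{Further discussion and questions}\label{discussion-section}

The constant $2+\sqrt3$ of \cite{HK} has a local explanation. Its square is the minimum of $(3+2u)(1+2/u)$ over $u>0$, which is the lower bound for the gain at one crossing flip. The minimizing braids are built from one such flip per period and nothing else. In all other cases we estimated $\lambda^m$ only as closely as Theorem~\ref{main-thm} required.

\begin{ques}
Consider pseudo-Anosov sphere maps with two chosen fixed points, and omit those whose dilatation is $\lambda_{a,b}$ for some coprime $a,b$ with $a+b\le m$. What is the infimum of $\lambda^m$ over the remaining maps?
\end{ques}

Our argument uses the sphere twice: to find two rotated fixed points, and to make every face a bigon. It gives no new lower bound for general mapping classes of closed surfaces. In particular it does not address the question of Hironaka \cite{Hi}, whether the $g$-th power of the least dilatation in genus $g$ tends to $(3+\sqrt5)/2$.

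\begin{ques}
Can sizes of one-pronged singularities be used to find the least dilatation on a torus with $n$ marked points?
\end{ques}

\end{document}
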